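# Square-root dependence on the clique size for independent sets in locally sparse graphs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A graph is *$(k,r)$-locally-sparse* if every neighborhood contains at most $k$ copies of $K_r$. This includes all $K_{r+1}$-free graphs. We write $\chi_c$ for the correspondence chromatic number, so $\chi\le\chi_c$. Logarithms are natural, and implied constants are absolute unless subscripted.

### Previous results

Let $G$ have $n$ vertices and maximum degree $\Delta$. For $k=\Delta^{\varepsilon r}$ and $r=O(\log\log\Delta/\log\log\log\Delta)$, Dhawan [9] proved
$$\alpha(G)\ge(1-o(1))\frac{n}{\eta\Delta},\qquad \chi_c(G)=O(\eta\Delta),\qquad \eta=\varepsilon+\frac{r\log\log\Delta}{\log\Delta}.$$
More is now known for $K_{r+1}$-free graphs.

* OpenAI [14] proved $\alpha(G)=\Omega_r(n\log\Delta/\Delta)$, as conjectured in [1].
* Kang [13] obtained $\alpha(G)=\Omega(n\log\Delta/(r\Delta))$. Davies, Dhawan, Methuku, Nguyen and Seo [8] extended this, with the same linear dependence on $r$, to fractional coloring with local demands.
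* A companion manuscript of OpenAI [15], which I cite from memory, gives $\chi_c(G)=O_r(\Delta/\log\Delta)$. I claim no novelty for that statement.
* For large $r$, the bound $O(\Delta\sqrt{\log r/\log\Delta})$ holds for $n/\alpha$ [5] and for $\chi_c$ [6].

### New results

**Theorem 1.** There are absolute constants $c,C>0$ with the following property. Let $r\ge2$, $1\le k<\Delta^r$ and $D=\Delta/k^{1/r}$. Every $n$-vertex $(k,r)$-locally-sparse graph $G$ of maximum degree at most $\Delta$ satisfies
$$\text{(a)}\quad \alpha(G)\ge \frac{c}{\sqrt r\,\log^3 r}\cdot\frac{n\log D}{\Delta},\qquad\qquad \text{(b)}\quad \chi_c(G)\le \frac{Cr\Delta}{\log D}.$$

Part (a) replaces the factor $r$ of [8, 13] by $r^{1/2+o(1)}$ for the independence number, so it is new even for $K_{r+1}$-free graphs. Part (b) carries the linear dependence from fractional coloring to correspondence coloring. Compared with [9], for $\varepsilon$ bounded away from 1, both parts remove the additive $\varepsilon$, the factor $\log\log\Delta$ and the restriction on $r$.

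Every $K_r$ contains a spanning copy of each $r$-vertex graph $F$. Hence (b) proves the conjecture of Anderson, Dhawan and Kuchukova [4], restated in [9]: if each neighborhood contains at most $k$ copies of $F$, then $\chi_c=O_F(\Delta/\log(\Delta k^{-1/|V(F)|}))$.

A *cover* is a graph whose vertices (*colors*) are partitioned into independent sets (*lists*) so that no color has two neighbors in one list. We deduce (b) from the next theorem, which proves the color-degree form of the Alon–Krivelevich–Sudakov conjecture [2] posed in [3].

**Theorem 2.** There is an absolute $C$ such that, for $r,d\ge2$, every $K_{r+1}$-free cover with maximum degree at most $d$ and lists of size at least $Crd/\log d$ has an independent transversal.

Anderson, Bernshteyn and Dhawan [3] asked whether the constant in the Alon–Krivelevich–Sudakov bound can be independent of the forbidden graph. It cannot.

**Theorem 3.** For fixed $r\ge2$ and $\Delta\to\infty$, there are $K_{r+1}$-free graphs of maximum degree at most $\Delta$ with $\alpha/n\le(4+o(1))\log\Delta/(\Delta\log r)$.

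The optimal dependence on $r$ in (a) thus lies between $\log r$ and $\sqrt r\log^3r$. I do not determine it.

### Method

We use the potential of [14], adapted there from Davies [7]. We also use the idea of [13, 14] that many triangles allow an improving change of weights.

The main new step is *compensation*. When a neighborhood is deleted, we move weight onto nearby non-neighbors to cancel the cost of its internal edges. If this fails often, sampling produces a nearly complete bipartite graph, which an Erdős–Szemerédi argument [11] rules out.

The coloring proof uses Johansson's weighted nibble [12] and a degeneracy ordering of triangles, as in [10]. We quote only two tools.

* **Local lemma.** Events determined by independent variables can all be avoided if, for each event, the probabilities of the events sharing a variable with it (itself included) sum to at most $1/4$.
* **Freedman's inequality.** A martingale with increments bounded by $b$ and total conditional variance at most $V$ drops by $t$ with probability at most $\exp(-t^2/(2V+2bt))$.

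## 2. Weighted graphs

Give the vertices positive weights $w_v$. Inner products and norms are taken with respect to $w$, and $\|\cdot\|=\|\cdot\|_2$. Put
$$(Af)(v)=\sum_{u\sim v}w_uf(u),\qquad L_v=w(N(v)),$$
$$e(X,Z)=\langle 1_X,A1_Z\rangle,\qquad \operatorname{cd}(u,v)=w(N(u)\cap N(v)).$$
The *mass* of an edge or triangle is the product of its vertex weights. Let $M$ and $T$ be the total edge mass and triangle mass.

The first lemma is a short substitute for the random-walk entropy argument of [14].

**Lemma 4.** If $\kappa>0$ and $T>\kappa M$, there is a set $X$ with $a=w(X)\ge\kappa$ and $\|A1_X\|_{3/2}^{3/2}\ge a^{5/2}$.

*Proof.* Repeatedly delete edges of codegree below $\kappa$. Some triangle survives, and it suffices to work in the remaining graph.

Choose an ordered triangle $(u,v_0,v_1)$ proportionally to its mass. Then choose $v_2\in N(u)\cap N(v_1)$ and $v_3\in N(u)\cap N(v_2)$, each proportionally to $w$. The tuples $(u,v_0,v_1,v_2)$ and $(u,v_1,v_2,v_3)$ have the same law. The law of the first is symmetric under $u\leftrightarrow v_1$.

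Write $\mathrm H(z\mid\cdot)=\mathbb E\log(w_z/\mathbb P(z\mid\cdot))$. For a fixed $z$, the decrease in $\mathrm H$ under further conditioning is the ordinary conditional mutual information $\mathrm I$. Put $h=\mathbb E\log\operatorname{cd}(v_0,v_1)$. Then
$$\mathrm H(u\mid v_0,v_1)=\mathrm H(v_2\mid u,v_0,v_1)=\mathrm H(v_3\mid u,v_0,v_1,v_2)=h.$$
By the two symmetries and the Markov property, there is a $\gamma$ with
$$\mathrm H(v_3\mid v_1,v_2)=\mathrm H(v_2\mid v_0,v_1)=\mathrm H(v_2\mid u,v_0)=\mathrm H(v_3\mid u,v_0,v_1)=h+\gamma.$$
Therefore
$$J:=\mathrm I(u;v_3\mid v_0,v_1)\le \mathrm I(u;v_2\mid v_0,v_1)+\mathrm I(u;v_3\mid v_0,v_1,v_2)\le2\gamma.$$
Let $X=N(v_0)\cap N(v_1)$. Since $u\in X\cap N(v_3)$, we have $\mathbb E\log (A1_X)(v_3)\ge \mathrm H(u\mid v_0,v_1,v_3)=h-J$. Jensen's inequality gives
$$\mathbb E\log\|A1_X\|_{3/2}^{3/2}\ge \mathrm H(v_3\mid v_0,v_1)+\tfrac32(h-J)=\tfrac52h+\gamma-\tfrac12J\ge\tfrac52\,\mathbb E\log w(X).\qquad\square$$

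Call a nonempty set $P$ *$\varepsilon$-thin* if $w(N(v)\cap P)\le\varepsilon w(P)$ for all $v\in P$. For $0<\varepsilon<1$ we have:

> **Thinning.** A nonempty set $X$ of clique number at most $r$ has an $\varepsilon$-thin subset of weight at least $\varepsilon^rw(X)$.

Indeed, pass repeatedly to the neighborhood of a violating vertex. Each step lowers the clique number.

A *move* on a nonempty set $Q$ is a random function $q\ge0$ with $\mathbb Eq_v=1$ for all $v$ and $q=1$ outside $Q$. For $Y>0$, its *drift* at $v$ is
$$\operatorname{dr}_Y(v)=\mathbb E[q_v\log q_v]+Y\sum_{u\sim v}w_u\operatorname{Cov}(q_u,q_v).$$

**Lemma 5.** There is an absolute $C_0$ with the following property. Suppose the clique number is at most $r$, and
$$w(X)\le a,\qquad w(Z)\le b,\qquad e(X,Z)\ge pab,$$
where $0<a\le b$ and $0<p\le1$. If $Ypb\ge C_0(r\log(2/p)+\log(b/a))$, then some move on a set $Q\subseteq X\cup Z$ has drift at most $-Ypa/20$ throughout $Q$. In a cover, $Q$ has at most $20/p$ colors in each list.

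*Proof.* Assign the vertices of $X\cap Z$ randomly to the two sides. We may thus assume that $X,Z$ are disjoint and $e(X,Z)\ge pab/4$.

Put $\varepsilon=p/200$. By repeated thinning, partition all but weight $\varepsilon a$ of $X$ into $\varepsilon$-thin parts of weight at least $\varepsilon^{r+1}a$. Do the same for $Z$, with $b$ in place of $a$. Discard the remainders. Then repeatedly discard vertices of $X$ with weighted degree below $pb/10$ into $Z$, and vertices of $Z$ with weighted degree below $pa/10$ into $X$.

We lose at most $0.21pab$ from $e(X,Z)$, so nonempty sets $X',Z'$ remain. Let $Q=X'\cup Z'$. Colors in one list have disjoint neighborhoods, so the degree conditions give the last assertion.

Put $\rho=a/b$. For the original parts $P$, take disjoint events $E_P$ of probability $w(P)/(2b)$ if $P\subseteq X$, and $\rho w(P)/(2b)$ if $P\subseteq Z$. They fit inside an event $E$ of probability $\rho$. Define
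$$q_v=\frac{2b}{w(P)}1_{E_P}\quad(v\in X'\cap P),\qquad q_v=\frac{2b}{w(P)}1_{E_P}+1_{E^c}\quad(v\in Z'\cap P).$$
Covariances equal $-1$ between $X'$ and $Z'$, and are nonpositive between different parts. Within a part $P$ they are at most $2b/w(P)$ on $X'$ and $2a/w(P)$ on $Z'$.

So the drift is at most $\log(2/(\rho\varepsilon^{r+1}))-0.09\,Ypb$ on $X'$, and at most $\rho$ times this on $Z'$. For large $C_0$, the logarithm is at most $0.04\,Ypb$. $\square$

## 3. Independent sets

Until the last paragraph of this section, $G$ has clique number at most $r$. We may assume that $r$ exceeds any given absolute constant. Put
$$\ell=\log r,\qquad K=\sqrt r\,\ell^3.$$
Let $w\ge0$ maximize
$$F(w)=\sum_vw_v(1-\log w_v)-\sum_{uv\in E(G)}w_uw_v,$$
and call the maximum $F^*(G)$. Then $w>0$ and $\log(1/w_v)=L_v$. Hence, for every function $h\ge-1$,
$$0\le F(w)-F((1+h)w)=\sum_vw_v\varphi(h(v))+\tfrac12\langle h,Ah\rangle, \tag{1}$$
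where $\varphi(t)=(1+t)\log(1+t)-t\le t^2$. Letting $h\to0$ shows that $I+A$ is positive semidefinite. The loss in (1) is at most the positive semidefinite form
$$\mathcal E(h)=\|h\|^2+\tfrac12\langle h,Ah\rangle.$$

**Proposition 6.** There are functions $h_x\ge-1$, with $h_x=-1$ on $N(x)$, such that $\sum_xw_x\mathcal E(h_x)=O(KM)$.

We prove this in §§3.1–3.4.

### 3.1 Consequences of optimality

Every move satisfies $\mathbb E[F(w)-F(qw)]=\sum_vw_v\operatorname{dr}_{1/2}(v)$. So the hypotheses of Lemma 5 never hold with $Y=1/2$. For sets $X,Z$ of weights $a,b>0$, it follows that
$$e(X,Z)=O\big(r\min(a,b)(1+|\log a|+|\log b|)\big). \tag{2}$$
Indeed, if $a\le b$ and $e(X,Z)\ge a$, use $p=e(X,Z)/(ab)\ge1/b$.

**Lemma 7.** For fixed $j\ge0$ and $1<p<\infty$, we have $\|A^j1_X\|_p=O_{j,p}(r^j\max(1,w(X)))$.

*Proof.* Let $f_j=A^j1_X/(r^j\max(1,w(X)))$. It suffices to show that $w(f_j>t)=O_{j,p}(t^{-p})$ for every $p>1$. This is clear for $j=0$.

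For the induction step, put $\theta=1/p$. By (2), sets $X',Z$ of weights $a,b$ satisfy
$$e(X',Z)=O_\theta\big(r(a^{\theta/2}+a^{(1+\theta)/2})b^{1-\theta}\big).$$
Integrate this over the level sets $X'=\{f_j>t\}$. The integral is bounded by the induction hypothesis, used with an exponent near 1 for $t\le1$ and a large exponent for $t>1$. We get $\langle f_{j+1},1_Z\rangle=O_{j,\theta}(b^{1-\theta})$. Now take $Z=\{f_{j+1}>t\}$. $\square$

Put $\psi(s)=10^{-4}\min(s,s^2/(r\ell))$.

**Lemma 8.** If $w(R)=s$ and $\psi(s)\ge1$, then the set $P(R)=\{x:w(R\setminus N(x))\le\psi(s)\}$ has weight at most $se^{-\psi(s)}$.

*Proof.* Write $\mathrm d(P,R)=e(P,R)/(w(P)w(R))$. For any nonempty $P$, apply (1) to $h=s1_P/w(P)-1_R$. Since $\varphi\le1$ on $[-1,0]$ and $\varphi(t)\le t\log(1+t)$ for $t\ge0$, we obtain
$$\tfrac s2\big(2\,\mathrm d(P,R)-\mathrm d(P,P)-\mathrm d(R,R)\big)\le1+\log(1+s/w(P)). \tag{3}$$
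Suppose the lemma fails, and put $\varepsilon=\psi(s)/s$. Taking $P=P(R)$ in (3) gives $\mathrm d(R,R)\ge1-8\varepsilon$. Hence $R'=\{v\in R:w(R\setminus N(v))\le16\varepsilon s\}$ has weight at least $s/2$.

Let $C$ be a maximum clique in $R'$, and put $m=\lfloor64\varepsilon r\rfloor$. By Markov's inequality, the vertices $v\in R'$ with $|C\setminus N(v)|\le m$ have weight at least $s/4$. Some class of them, of weight at least $s/(4(r+1)^m)$, shares the same set $C\setminus N(v)$. Since $C$ is maximum, this class has clique number at most $m$.

Thinning it gives $P\subseteq R'$ with $w(P)\ge sr^{-2m}/4$, $\mathrm d(P,P)\le1/2$ and $\mathrm d(P,R)\ge1-16\varepsilon$. Now (3) gives
$$s/5\le3+128\varepsilon r\ell\le3+0.02s.$$
This contradicts $s\ge10^4$. $\square$

### 3.2 Localizing the triangles

**Lemma 9.** There are an absolute constant $C_1$ and sets $Q_i$, $i\in\mathcal I$, with the following properties.

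1. $|\mathcal I|\le8M$ and $w(Q_i)\le r^{C_1}$.
2. The numbers $m(i,i')=\langle1_{Q_i},(I+A)1_{Q_{i'}}\rangle$ satisfy $\sum_{i'}m(i,i')^{3/2}\le r^{C_1}$ for every $i$.
3. Each ordered edge $(x,u)$ has a set $Q(x,u)$, either empty or some $Q_i$ containing $x$, with $w(N(x)\cap Q(x,u))\le r\ell^2/2$. Moreover,
$$\sum_{(x,u)}w_xw_u\operatorname{far}(x,u)=O(M),\quad\text{where }\operatorname{far}(x,u)=w\big((N(x)\cap N(u))\setminus Q(x,u)\big).$$

*Proof.* Take a maximal family of edge-disjoint subgraphs $G_i$, each with edge mass at least $1/8$, weighted minimum degree at least $r^{-31}$, and vertex set $V_i$ of weight at most $r^{30}$. There are at most $8M$ of them. Let $G_0$ consist of the unused edges, and let $A_i$ be the operator of $G_i$.

We claim that $T(G_0)\le M$. Otherwise Lemma 4 gives $X$ of weight $a\ge1$ such that $f=A_01_X$ has $\|f\|_{3/2}^{3/2}\ge a^{5/2}$. Lemma 7 gives $a=O(r^{3/2})$, and then $\|f\|_{5/4}^{5/4}\le r^4$. Thus $Z=\{f\ge r^{-20}\}$ has weight at most $r^{29}$, and its complement contributes at most $1/r$ to $\|f\|_{3/2}^{3/2}$. As $f\le a$, we get $\langle f,1_Z\rangle\ge1/2$. So $G_0[X\cup Z]$ has edge mass at least $1/4$. Repeatedly deleting vertices of degree below $r^{-31}$ leaves a new member of the family, a contradiction.

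For a set $S$ of weight at most $r^{O(1)}$, put $S^+=S\cup\{A1_S\ge r^{-C}\}$, with $C$ large in terms of that exponent. Lemma 7 with $p=3/2$ gives
$$w(S^+)\le r^{O(1)},\qquad 1_{S^+}\le r^{O(1)}(I+A)1_S,\qquad\sum_{v\notin S^+}w_v(A1_S)(v)^2\le1. \tag{4}$$
Set $Q_i=(V_i^+)^+$. This gives property 1.

For property 2, let $f=(I+A)^51_{V_i}$. By (4), the minimum degree condition and Hölder's inequality,
$$m(i,i')\le r^{O(1)}\langle1_{V_{i'}},f\rangle\le r^{O(1)}\|A_{i'}f\|_1\le r^{O(1)}\|A_{i'}f\|_{3/2}.$$
Edge-disjointness gives $\sum_{i'}\|A_{i'}f\|_{3/2}^{3/2}\le\|Af\|_{3/2}^{3/2}$, which is at most $r^{O(1)}$ by Lemma 7.

For property 3, first let $Q(x,u)=Q_i$ for some $i$ with $x,u\in V_i^+$, and let it be empty if no such $i$ exists. In the second case, each triangle on $xu$ either lies in $G_0$ or has two vertices in some $V_i$ and the third outside $V_i^+$. So the claim and (4), applied to $V_i$ and $V_i^+$, bound the required sum by $O(M+|\mathcal I|)$.

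Finally, reset $Q(x,u)$ to be empty whenever $w(N(x)\cap Q(x,u))>r\ell^2/2$. By (2), for each $i$ the vertices $x$ with $w(N(x)\cap Q_i)>r\ell^2/2$ have weight at most $e^{-\Omega(\ell^2)}$. So resetting adds at most $\sum_ie^{-\Omega(\ell^2)}w(Q_i)^2\le|\mathcal I|$. $\square$

### 3.3 Compensation

Call distinct $i,i'\in\mathcal I$ *linked* if $m(i,i')\ge r^{-2C_1-4}$. By Lemma 9, this graph on $\mathcal I$ has maximum degree at most $r^{O(1)}$, and
$$\sum_{i\ne i'\text{ unlinked}}m(i,i')^2\le r^{-2}|\mathcal I|. \tag{5}$$

Fix a vertex $x$. Set aside $N_1=\{u\in N(x):\operatorname{cd}(x,u)>r\ell^2\}$. While some $Q_i\ni x$ meets the remainder of $N(x)$ in weight at least $K$, remove that intersection and call it $B_i$. Let $\mathcal I_x$ be the set of indices used, let $N_2$ be the final remainder, and put $N_0=N_1\cup N_2$.

For $u\in N_1$ we have $\operatorname{cd}(x,u)\le2\operatorname{far}(x,u)$. For $u\in N_2$ we have $w(N(u)\cap N_2)\le K+\operatorname{far}(x,u)$. Hence
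$$\mathcal E(1_{N_0})=O\Big(KL_x+\sum_{u\sim x}w_u\operatorname{far}(x,u)\Big). \tag{6}$$

For each connected component $\mathcal C$ of $\mathcal I_x$ under linking, put
$$j=|\mathcal C|,\qquad U=\bigcup_{i\in\mathcal C}Q_i,\qquad B=\bigcup_{i\in\mathcal C}B_i,\qquad\lambda=w(B)\ge Kj.$$
Among functions $0\le g\le K1_{U\setminus N(x)}$, choose one minimizing
$$2K\|g\|_1+\tfrac12\langle g-1_B,A(g-1_B)\rangle.$$
Put $h_{\mathcal C}=g-1_B$, $f=-Ah_{\mathcal C}$ and $S=\langle1_B,f\rangle$. The first-order conditions on $U\setminus N(x)$ are
$$f>2K\ \Rightarrow\ g=K,\qquad\qquad g>0\ \Rightarrow\ f\ge2K. \tag{7}$$
Thus $\langle g,f\rangle\ge2K\|g\|_1\ge2\|g\|^2$. Since $\langle h_{\mathcal C},Ah_{\mathcal C}\rangle=S-\langle g,f\rangle$, we obtain
$$\mathcal E(h_{\mathcal C})\le\lambda+S/2,\qquad 0\le\langle h_{\mathcal C},(I+A)h_{\mathcal C}\rangle\le\lambda+S-\tfrac12\langle g,f\rangle. \tag{8}$$
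Call $\mathcal C$ *bad for $x$* if $S>40K\lambda$.

**Lemma 10.** For each $\mathcal C\subseteq\mathcal I$ of size $j\ge1$, the vertices $x$ for which $\mathcal C$ is a bad component have total weight at most $e^{-\ell^2j}$.

*Proof of Proposition 6, assuming Lemma 10.* Put $h_x=-1_{N_0}+\sum_{\mathcal C}h_{\mathcal C}$. This equals $-1$ on $N(x)$ and is nonnegative elsewhere. Since $\mathcal E$ is positive semidefinite and $|h_{\mathcal C}|\le K\sum_{i\in\mathcal C}1_{Q_i}$,
$$\tfrac12\mathcal E(h_x)\le\mathcal E(1_{N_0})+\sum_{\mathcal C}\mathcal E(h_{\mathcal C})+K^2\sum_{i\ne i'\in\mathcal I_x\text{ unlinked}}m(i,i').$$
Multiply by $w_x$ and sum over $x$.

* By (6), (8) and Lemma 9, the first term and the components that are not bad contribute $O(KM)$.
* The vertices $x$ with $i,i'\in\mathcal I_x$ have weight at most $w(Q_i\cap Q_{i'})\le m(i,i')$. So the last term contributes $O(M)$ by (5).
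* There are at most $|\mathcal I|r^{O(j)}$ connected $j$-subsets of $\mathcal I$, and always $S\le\lambda^2\le(jr^{C_1})^2$. So bad components contribute at most $|\mathcal I|\sum_{j\ge1}r^{O(j)}e^{-\ell^2j}=O(M)$. $\square$

### 3.4 Proof of Lemma 10

Let $\mathcal C$ be bad for $x$. We show that $x$ is nearly complete to a set described by a small random sample.

**Choosing a level.** On $B$ we have $f\le A1_B\le\mu:=\min(\lambda,r\ell^2)$. The vertices with $f\le20K$ contribute at most $S/2$ to $S$. By dyadic pigeonholing, there is $t\in[10K,\mu]$ such that $R_0=\{u\in B:f(u)\ge t\}$ has weight
$$s_0=\Omega(S/(t\ell)).$$
In particular $s_0=\Omega(K/\ell)$, so $s_0\ge1$. Cauchy–Schwarz for $I+A$ and (8) give
$$(ts_0)^2\le\langle1_{R_0},(I+A)(-h_{\mathcal C})\rangle^2\le2s_0^2\cdot2S.$$
Hence $t^2\le4S$.

Put $\zeta=S\mu/(Kt^2)$. For every $s\ge s_0/2$ we have
$$\psi(s)=\Omega\Big(\frac{S}{t\,r\ell^3}\min(r\ell^2,S/t)\Big).$$
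The minimum is at least $K\mu/t$, since $t\ge K$, $\mu\le r\ell^2$ and $S\ge K\mu$. It is also at least $t/4$. Using $K^2=r\ell^6$ and $j\le S/K^2$, these two bounds give
$$\psi(s)=\Omega\big(\ell^3(\zeta+j)\big). \tag{9}$$

By (8), $\langle g,f\rangle\le4S$, so $\|h_{\mathcal C}\|_1\le3S/K$. By (7), the set $R_1=\{u\in U\setminus N(x):f(u)>t/4\}$ has weight at most $16S/(Kt)\le16\zeta$.

**Sampling.** Let $\beta$ be the integer power of 2 in $(t/(24\mu),t/(12\mu)]$. It has $O(\ell)$ possible values. Put $C_2=C_1+1$ and $\tau=4C_2\ell/(\beta t)$. Then $\tau\le1$ and $\tau\|h_{\mathcal C}\|_1=O(\ell\zeta)$.

At each $v\in U$, place independent Poisson numbers $\Pi^+(v)$ and $\Pi^-(v)$ of points, with means $\tau w_v1_B(v)$ and $\tau w_vg(v)$. Call this law $\nu_x$. Define
$$\Theta(u)=(1+\beta)^{\Pi^+(N(u))}(1-\beta)^{\Pi^-(N(u))},\qquad R=\{u\in U:\Theta(u)\ge r^{2C_2}\}.$$
The set $R$ is determined by $\mathcal C$, $\beta$ and $\Pi^\pm$, without reference to $x$.

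We have $\mathbb E\Theta(u)=e^{\tau\beta f(u)}$. So a vertex with $f(u)\le t/4$ lies in $R$ with probability at most $r^{-C_2}$. For $u\in R_0$ we have $(Ag)(u)\le(A1_B)(u)\le\mu$, whence
$$\mathbb E[\Theta(u)^{-1}]\le\exp\big(\tau(-\beta f(u)+3\beta^2\mu)\big)\le r^{-3C_2}.$$
So such a vertex lies outside $R$ with probability at most $r^{-C_2}$.

Since $w(U)\le jr^{C_1}$, Markov's inequality shows that with probability at least $1/2$,
$$s:=w(R)\ge s_0/2,\qquad w(R\setminus N(x))\le16\zeta+j,\qquad\Pi^+(U)+\Pi^-(U)=O(\ell\zeta). \tag{10}$$
On this event, (9) gives $x\in P(R)$ and $\psi(s)\ge4\ell^2j$.

**Changing measure.** Let $\nu$ be the law under which all $\Pi^\pm(v)$, $v\in U$, are independent Poisson with means $r^{-C_1}w_v$. It does not depend on $x$, and its total mean is at most $2j$. On the event (10),
$$\frac{d\nu_x}{d\nu}\le e^{2j}(Kr^{C_1})^{O(\ell\zeta)}\le e^{\psi(s)/2},$$
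again by (9). Therefore
$$\tfrac12\le\mathbb E_\nu\big[1_{x\in P(R)}\,1_{\psi(s)\ge4\ell^2j}\,e^{\psi(s)/2}\big].$$
Multiply by $w_x$ and sum over the bad $x$ with a given $\beta$. By Lemma 8, their weight is at most $2w(U)e^{-2\ell^2j}$. Summing over $\beta$ proves the lemma. $\square$

### 3.5 Proof of Theorem 1(a)

Let $G$ be $K_{r+1}$-free, with $n\ge1$ vertices and degrees at most $d$, where $d\ge3$. Put $W=\sum_v w_v$ and $y=n/W$. Then $F^*(G)=W+M$ and
$$2M=\sum_v w_v\log(1/w_v)\le W\log y.$$
The constant weights $1/d$ show that $F^*(G)\ge n/d$. Hence $y/d\le1+\frac12\log y\le\sqrt y$, so $y\le d^2$ and $M\le W\log d$.

By Proposition 6, some $x$ has $\mathcal E(h_x)=O(K\log d)$. The weights $(1+h_x)w$ vanish on $N(x)$, and $x$ contributes at most 1 to their potential. So
$$F^*(G-N[x])\ge F^*(G)-O(K\log d).$$
Induction on $n$, with $d$ fixed, gives $\alpha(G)=\Omega(F^*(G)/(K\log d))$. The constant weights $\log d/(2d)$ give $F^*(G)\ge n\log^2d/(8d)$. Thus
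$$\alpha(G)=\Omega\Big(\frac{n\log d}{Kd}\Big). \tag{11}$$

Now let $G$ be $(k,r)$-locally-sparse. If $D<4$, the greedy bound suffices. Otherwise keep each vertex with probability $\sqrt D/\Delta$. Then delete the kept vertices that have degree above $4\sqrt D$ or lie in a kept $K_{r+1}$. A kept vertex is deleted with probability at most $1/4+D^{-r/2}\le1/2$. So some outcome leaves at least $n\sqrt D/(2\Delta)$ vertices. Apply (11) to them with $d=4\sqrt D$. $\square$

## 4. Coloring

The local lemma has the following consequence.

> **Transversal lemma.** Choose one element independently from each of finitely many disjoint parts. Suppose each forbidden set has at most $m$ elements. If, for each part, the probabilities of choosing the forbidden sets that meet it sum to at most $1/(4m)$, then some choice contains no forbidden set.

### 4.1 Setup for Theorem 2

Assume that all lists have size $N=\lceil Crd/\log d\rceil$. If $N\ge8d$, apply the transversal lemma with uniform choices. Otherwise $r\le8\log d/C$, so taking $C$ large makes $d$ as large as we wish. Put
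$$\omega=d^{0.01}/N\le d^{-0.98},\qquad\eta=d^{-0.05}.$$
Write $\Lambda_v$ for the list containing $v$. For weights $w$, a parameter $Y\ge1$ and a list $\Lambda$, define
$$\phi_v=\log(\omega/w_v)-YL_v,\qquad\Phi_\Lambda=\sum_{v\in\Lambda}w_v\phi_v.$$

To *clean*, repeatedly delete colors with $\phi_v<0$ or $w_v<d^{-1.1}$. This lowers each $\Phi_\Lambda$ by at most $8d^{-0.1}\log d\le\eta$. If the state is clean and every $\Phi_\Lambda\ge0.005\log d$, then
$$d^{-1.1}\le w_v\le\omega,\qquad0\le\phi_v,\,YL_v\le\log d,\qquad\tfrac13\le w(\Lambda)\le d^{0.01}. \tag{12}$$
The lower bound on $w(\Lambda)$ holds because Jensen's inequality gives $\Phi_\Lambda\le0.01\,w(\Lambda)\log d+1$.

**Lemma 11.** There is an absolute $C_3$ with the following property. Assume (12) and $C_3r\le Y\le24\log d$. Then we can select independent colors from some lists, remove those lists and all neighbors of the selected colors, and reweight the remaining colors. This can be done so that, with $Y'=(1+\eta/10)Y$ in place of $Y$, each remaining $\Phi_\Lambda$ drops by at most $\eta$.

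This implies Theorem 2. Start with $w=1/N$ and $Y=C_3r$, so that $\Phi_\Lambda\ge0.009\log d$ when $C\ge1000C_3$. Alternate cleaning and Lemma 11. After $O(\eta^{-1}\log\log d)$ rounds we have $Y\ge24\log d$, and each $\Phi_\Lambda$ has dropped by only $O(\log\log d)$. Then (12) gives $L_v\le1/24$. Choose colors proportionally to $w$. The edges meeting a list have total probability at most $1/8$, so the transversal lemma finishes the coloring.

### 4.2 Proof of Lemma 11

**Moves.** Call a move on $Q$ *good* if its drift is at most $-\log^{-6}d$ on $Q$, and $w(Q)$ and all $|Q\cap\Lambda|$ are at most $\log^6d$. Take a maximal family of good moves on disjoint sets, and let $B$ be the union of these sets.

We claim that every subgraph avoiding $B$ has $T\le M/1000$. Otherwise Lemma 4, applied in that subgraph, gives $X$ of weight $a\ge10^{-3}$ with
$$\int_0^1\tfrac32y^{1/2}\,w(A1_X>ya)\,dy\ge a.$$
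For some $y\in(0,1]$, the set $Z=\{A1_X>ya\}$ therefore has $t:=9w(Z)/a\ge y^{-4/3}$. Thus $e(X,Z)\ge t^{1/4}a^2/9$. For large $C_3$, Lemma 5 applies with $b=ta$ and $p=t^{-3/4}/9$. By (12), $t^{1/4}a\le9\log d$, so the resulting move is good. This contradicts maximality.

**Ordering.** Let $\operatorname{cd}'$ denote codegree after deleting $B$. For any nonempty $U$ disjoint from $B$, apply the claim to the edges that avoid $B$ and meet $U$. This gives
$$\sum_{v\in U}w_v\sum_{u\in U\cap N(v)}w_u\operatorname{cd}'(u,v)\le\frac6{1000}\sum_{v\in U}w_vL_v.$$
Removing suitable vertices one at a time, we can therefore order the colors, with $B$ first, so that
$$\sum_{u\sim v,\ u>v}w_u\operatorname{cd}'(u,v)\le L_v/160\qquad(v\notin B). \tag{13}$$

**The random step.** Run the moves independently, giving multipliers $q_v$. Independently, give each color $x\notin B$ a state, which assigns a factor to each of its neighbors:

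| state | probability | earlier neighbors | later neighbors |
|---|---|---|---|
| chosen | $\eta w_x$ | 0 | 0 |
| low | $\eta w_x$ | 4 | 0 |
| high | $2\eta w_x$ | 0 | 2 |
| idle | $1-4\eta w_x$ | 1 | 1 |

Colors in $B$ are idle. Let $\pi_v$ be the product of the factors assigned to $v$. Then $\mathbb E\pi_v=1$ and $\mathbb E[\pi_v\log\pi_v]\le6\eta L_v$.

*Keep* each chosen color that has no earlier chosen neighbor. The kept colors are independent. Each list containing a kept color selects one and is removed. Let $\rho_u$ be the indicator that $\Lambda_u$ remains. Put
$$\delta_v=\eta\,w(\Lambda_v\cap B)+\eta\log^2d\cdot1_{v\in B},\qquad\tilde w_v=(1-\delta_v)w_vq_v\pi_v,\qquad w'_v=\tilde w_v1_{\tilde w_v\le\omega}.$$
Neighbors of selected colors get weight zero. The new potential of a remaining list $\Lambda$ is $\Psi(w')$, where
$$\Psi(z)=\sum_{v\in\Lambda}z_v\Big(\log(\omega/z_v)-Y'\sum_{u\sim v}\rho_uz_u\Big).$$
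Truncation removes only negative terms, so $\Psi(w')\ge\Psi(\tilde w)$.

**Expectation.** For an edge $uv$ and a common neighbor $x\notin B$, the factors from $x$ have covariance $4\eta w_x\Gamma_x(u,v)$. Here $\Gamma_x=3$ if $u,v<x$, $\Gamma_x=1$ if $u,v>x$, and $\Gamma_x=-1$ otherwise.

For $x\in\Lambda_u\setminus(B\cup\{u\})$, consider the event that $x$ is chosen and all other colors of $\Lambda_u\cup N(x)\cup N(u)\cup N(v)$ are idle. These events are disjoint and have total probability $\eta w(\Lambda_u\setminus B)-o(\eta)$. On each of them, $\rho_u=0$ and $\pi_u=\pi_v=1$, because $x$ is adjacent to neither $u$ nor $v$. Since $w(\Lambda_u)\ge1/3$, the quantity $J_{uv}=(1+\eta/10)(1-\delta_u)\mathbb E[\pi_u\pi_v\rho_u]$ satisfies
$$J_{uv}\le1-\eta/5+4\eta\sum_xw_x\Gamma_x(u,v)-\eta\log^2d\cdot1_{u\in B}. \tag{14}$$
The term of $v$ in $\mathbb E\Psi(\tilde w)$ is at least $(1-\delta_v)w_v$ times
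$$\log(\omega/w_v)-\mathbb E[q_v\log q_v]-6\eta L_v-Y\sum_{u\sim v}w_u\mathbb E[q_uq_v]J_{uv}. \tag{15}$$

Suppose $v\notin B$, so that $q_v=1$. For a triangle $vux$ avoiding $B$, the sum $\Gamma_x(u,v)+\Gamma_u(x,v)$ equals $2$, $4$ or $0$ according as $v$ is first, middle or last. So (13) gives
$$\sum_{u,x\notin B}w_uw_x\Gamma_x(u,v)\le L_v/40.$$
For $u\in B$, (14) gives $J_{uv}\le1-\eta/5$. Hence $\sum_{u\sim v}w_uJ_{uv}\le(1-\eta/10)L_v$, and (15) is at least $\phi_v$ when $C_3\ge60$.

Suppose $v\in B$. Its drift is negative, so $\sum_{u\sim v}w_u\mathbb E[q_uq_v]\le L_v$. Also $J_{uv}\le1+12\eta\log d$. Hence (15) is at least $\phi_v+\log^{-6}d-18\eta\log^2d$.

The colors of $B$ thus give a gain of at least $\frac12w(\Lambda\cap B)\log^{-6}d$. This covers the loss
$$\sum_{v\in\Lambda}\delta_vw_v\phi_v\le\eta\,w(\Lambda\cap B)(d^{0.01}+\log^2d)\log d.$$
Therefore $\mathbb E\Psi(w')\ge\Phi_\Lambda$.

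**Concentration.** Put $\iota(v)=d^{-0.94}$ on $\Lambda$, $\iota(v)=d^{-1.94}$ on $N(\Lambda)$, and $\iota(v)=0$ elsewhere. The total of $\iota$ is at most $16d^{0.06}$. Changing $w'_v$ or $\rho_v$ changes $\Psi(w')$ by at most $\iota(v)$. Removing $\Lambda$ itself does not affect $\Psi$.

Expose the moves, and then the states in order, to form a Doob martingale. A good move on $Q$ has $|Q|\le d^{1.1}\log^6d$, so its increment is at most $\iota(Q)\le d^{-0.8}$.

The state of $x$ affects only the weights on $N(x)$, the removal of $\Lambda_x$, and the removal of lists of later chosen neighbors of $x$. Those later states are still unexposed. So changing the state of $x$ changes the conditional expectation by at most
$$b_x=\iota(N(x))+\iota(\Lambda_x\setminus\Lambda)+\sum_{y\sim x}\eta w_y\,\iota(\Lambda_y\setminus\Lambda)\le d^{-0.8}.$$
This step has conditional variance at most $4\eta w_xb_x^2$, and (12) gives $\sum_xw_xb_x\le d^{0.1}$. The total conditional variance, including the moves, is therefore at most $d^{-0.7}$.

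Freedman's inequality gives $\mathbb P(\Psi(w')<\Phi_\Lambda-\eta)\le e^{-\sqrt d}$. Each such event shares variables with $d^{O(1)}$ others, so the local lemma avoids them all. $\square$

### 4.3 Proof of Theorem 1(b)

Since $\chi_c\le\Delta+1$, we may assume that $D$ is large and $r\le\log D$. In a correspondence cover of $G$, each color has degree at most $\Delta$. It also lies in at most $k$ copies of $K_{r+1}$, because these project injectively to cliques through its vertex.

Put $g=\lceil\Delta/\sqrt D\rceil$ and $d=\lceil6\sqrt D\rceil$. Split each list into groups of size $g$, discarding the remainder, and choose one color uniformly from each group. Forbid copies of $K_{r+1}$ and stars with $d+1$ leaves. For each group, the forbidden sets meeting it have total probability at most
$$kg^{-r}+(d+2)\frac{(\Delta/g)^{d+1}}{(d+1)!}\le\frac1D+(d+2)2^{-d}\le\frac1{4(d+2)}.$$
The transversal lemma gives a $K_{r+1}$-free cover of maximum degree at most $d$. Lists of size $Cr\Delta/\log D$ leave at least $Cr\sqrt D/(2\log D)-1$ colors each. For large $C$, Theorem 2 applies. $\square$

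## 5. Proof of Theorem 3

Put $m=\lceil2\log(2\Delta)/\log r\rceil$ and $b=r\lfloor\Delta/(mr)\rfloor$. Let $n$ be a multiple of $b$, large in terms of $\Delta$. Let $J$ be the disjoint union of $n/b$ balanced complete $r$-partite graphs of order $b$. Superimpose $m$ independently and uniformly relabeled copies of $J$. The maximum degree is at most $mb\le\Delta$.

Every independent set of $J$ lies in one of $r^{n/b}$ sets of size $n/r$. So a fixed set of size $a=2n/b$ is independent in one copy with probability at most $r^{n/b-a}=r^{-a/2}$. The expected number of independent $a$-sets in the union is at most
$$(eb/2)^ar^{-ma/2}\le(e/4)^a,$$
which tends to 0 as $n\to\infty$.

Label each edge by one copy that contains it. The expected number of triangles with more than one label is $O_\Delta(1)$. Delete a vertex from each such triangle. Every remaining clique lies in a single copy, so it has at most $r$ vertices. With high probability only $o(n)$ vertices are deleted, and the independence ratio is at most
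$$(1+o(1))\frac2b=(4+o(1))\frac{\log\Delta}{\Delta\log r}.\qquad\square$$

## References

1. M. Ajtai, P. Erdős, J. Komlós, E. Szemerédi, *On Turán's theorem for sparse graphs*, Combinatorica 1 (1981).
2. N. Alon, M. Krivelevich, B. Sudakov, *Coloring graphs with sparse neighborhoods*, J. Combin. Theory Ser. B 77 (1999).
3. J. Anderson, A. Bernshteyn, A. Dhawan, *Coloring graphs with forbidden almost bipartite subgraphs*, arXiv:2203.07222.
4. J. Anderson, A. Dhawan, A. Kuchukova, *Coloring locally sparse graphs*, Electron. J. Combin. 33 (2026).
5. N. Bansal, A. Gupta, G. Guruganesh, *On the Lovász theta function for independent sets in sparse graphs*, arXiv:1504.04767.
6. M. Bonamy, T. Kelly, P. Nelson, L. Postle, *Bounding χ by a fraction of Δ for graphs without large cliques*, J. Combin. Theory Ser. B 157 (2022).
7. E. Davies, *Random independent sets and local sparsity*, arXiv:2609.04654.
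8. E. Davies, A. Dhawan, A. Methuku, H. Nguyen, J. Seo, *Fractional colorings of $K_r$-free graphs with local demands*, arXiv:2611.04297.
9. A. Dhawan, *Bounds for the independence and chromatic numbers of locally sparse graphs*, arXiv:2403.03054.
10. A. Dhawan, O. Janzer, A. Methuku, *Independent sets and colorings of $K_{t,t,t}$-free graphs*, arXiv:2511.17191.
11. P. Erdős, E. Szemerédi, *On a Ramsey type theorem*, Period. Math. Hungar. 2 (1972).
12. A. Johansson, *The choice number of sparse graphs*, manuscript, 1996.
13. Kang, 2026, as cited in [8].
14. OpenAI, *A logarithmic independence bound for clique-free graphs*, manuscript, 2026.
15. OpenAI, *Correspondence coloring with a forbidden clique*, manuscript, 2026.
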